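\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\g}{\mathfrak}
\newcommand{\s}{\mathsf}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\O}{\mathbb{O}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Exp}{\operatorname{Exp}}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\begin{document}
\title{Polar actions on symmetric spaces of noncompact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to orbit equivalence, all polar actions on symmetric spaces of noncompact type, with no restriction on the rank, the cohomogeneity or the orbit types. For polar homogeneous foliations we also solve the congruence problem.
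\end{abstract}

\maketitle

\section{Introduction}

A proper isometric action of a connected Lie group on a complete Riemannian manifold is \emph{polar} when some connected complete submanifold, called a section, intersects all the orbits and is perpendicular to them at each intersection point. Sections are totally geodesic, and the action is \emph{hyperpolar} when they are flat. Two actions are \emph{orbit equivalent} if an isometry takes the orbits of one onto the orbits of the other. We count trivial and transitive actions as polar.

On irreducible symmetric spaces of compact type these actions are classified. Dadok~\cite{Dadok} treated spheres, and Podest\`a and Thorbergsson~\cite{PT} treated projective spaces (see also~\cite{GK}). In higher rank, nontrivial polar actions are hyperpolar by a theorem of Kollross and Lytchak~\cite{KL}, and the hyperpolar ones were determined by Kollross~\cite{K02}.

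In noncompact type, complete classifications have been available only for real hyperbolic spaces~\cite{Wu} and complex hyperbolic spaces~\cite{DDK}. On other spaces, the known results need one of three additional hypotheses. The first is that the group be reductive algebraic, so that duality applies~\cite{K11}, or, on $\O\s{H}^2$, that it preserve a proper totally geodesic submanifold~\cite{K20}. The second is that the cohomogeneity be one. That classification was developed in~\cite{BB,BT03,BT04,BT13,DDO,DDR}, among other papers, and completed by Sanmart\'in-L\'opez and Solonenko~\cite{SS}. The third is that there be no singular orbits, so that the orbits form a homogeneous foliation. Such foliations were classified by Berndt, D\'iaz-Ramos and Tamaru when they are hyperpolar~\cite{BDT}, and by D\'iaz-Ramos and Lorenzo-Naveiro in codimension two on irreducible spaces~\cite{DL25} and, most recently, on spaces of rank one~\cite{DL26}.

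The aim of this article is to remove all these hypotheses.

Let $M=G/K$, with $G=I^0(M)$, be a symmetric space of noncompact type. It may be reducible, and its factors may be scaled arbitrarily. Fix an Iwasawa decomposition $\g{g}=\g{k}\oplus\g{a}\oplus\g{n}$, with set of simple roots $\Lambda$, and let $K_0$ be the identity component of the centralizer of $\g{a}$ in $K$. A subset $\Theta\subseteq\Lambda$ determines a boundary component $B_\Theta$, with isometry algebra $\g{g}_\Theta$, and subalgebras $\g{a}_\Theta\subseteq\g{a}$ and $\g{n}_\Theta\subseteq\g{n}$ (see \S\ref{sec:parabolic}). Extending the notation of~\cite{DL26}, for subspaces $\g{b}\subseteq\g{a}$ and $\g{v}\subseteq\g{n}$ we put
\[
\g{s}_{\g{b},\g{v}}=(\g{a}\ominus\g{b})\oplus(\g{n}\ominus\g{v}),
\]
where $\ominus$ denotes orthogonal complement. We say that a subalgebra $\g{h}\subseteq\g{g}$ is \emph{basic} for $M$ if, up to conjugation by an isometry of $M$, one of the following holds.
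\begin{enumerate}[\rm (a)]
\item $M$ is irreducible and $\g{h}=0$.
\item $M$ is irreducible of rank at least two, and $\g{h}$ is the fixed point algebra of a nontrivial involution of $\g{g}$ (a Hermann action).
\item $M$ is a product of two homothetic irreducible spaces, and $\g{h}$ is the graph of an isomorphism between their isometry algebras.
\item $\g{h}$ is one of seven exceptional subalgebras acting with cohomogeneity one. Five are reductive:
\begin{gather*}
\g{g}_{2(2)}\subset\g{so}(3,4),\qquad \g{g}_2(\C)\subset\g{so}(7,\C),\\
\g{sl}(3,\R)\subset\g{g}_{2(2)},\qquad \g{su}(1,2)\subset\g{g}_{2(2)},\qquad \g{sl}(3,\C)\subset\g{g}_2(\C).
\end{gather*}
The other two are $\g{g}_\Phi\oplus\g{a}_\Phi\oplus[\g{n}_\Phi,\g{n}_\Phi]$ in $\g{g}_{2(2)}$ and in $\g{g}_2(\C)$, where $\Phi$ consists of the long simple root.
\item $M$ has rank one and $\g{h}$ is a reductive algebraic subalgebra acting polarly. These were classified by Kollross~\cite{K11,K20}.
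\item $M$ has rank one, $\Lambda=\{\alpha\}$, and $\g{h}=\g{l}\oplus\g{s}_{\g{b},\g{v}}$. Here $\g{b}\in\{0,\g{a}\}$, $\g{v}$ is a real subspace of the root space $\g{g}_\alpha$, and $\g{l}$ is the Lie algebra of a closed connected subgroup $L\subseteq K_0$ that preserves $\g{v}$ and acts polarly on it with abelian sections.
\end{enumerate}

\begin{maintheorem}\label{th:main}
Let $M$ be a symmetric space of noncompact type.
\begin{enumerate}[\rm (1)]
\item Let $\Theta_1,\dots,\Theta_k$, $k\geq0$, be mutually orthogonal subsets of $\Lambda$ with union $\Theta$. Let $\g{h}_i\subseteq\g{g}_{\Theta_i}$ be basic for $B_{\Theta_i}$, and let $V$ be a subspace of $\g{a}_\Theta$. Then the connected subgroup of $G$ with Lie algebra
\begin{equation}\label{eq:main}
\g{h}_1\oplus\dots\oplus\g{h}_k\oplus V\oplus\g{n}_\Theta
\end{equation}
is closed and acts polarly on $M$.
\item Every polar action on $M$ is orbit equivalent to one of these.
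\end{enumerate}
\end{maintheorem}

In rank one this settles the two cases that remained open.

\begin{maincorollary}\label{cor:rank-one}
Every polar action on $\H\s{H}^n$ or $\O\s{H}^2$ is orbit equivalent to one of type {\rm (e)} or {\rm (f)}. For $\H\s{H}^n$, the data in {\rm (f)} are listed in Proposition~\ref{prop:quaternionic}. For $\O\s{H}^2$, the subspace $\g{v}\subseteq\O$ is arbitrary of dimension different from $5$, and one may take $\g{l}$ to be its normalizer in $\g{spin}(7)$.
\end{maincorollary}

For foliations we obtain a sharper statement. Call a pair $(\g{b},\g{v})$ \emph{admissible} if there is $\Theta\subseteq\Lambda$ such that $\g{v}=\bigoplus_C\g{v}_C$, where $C$ runs over the connected components of $\Theta$ in the Dynkin diagram, and each $C$ satisfies one of the following:
\begin{enumerate}[\rm (i)]
\item $\g{v}_C=\g{n}\cap\g{g}_C$ and $\g{a}\cap\g{g}_C\subseteq\g{b}$;
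\item $C=\{\alpha\}$, $\g{v}_C$ is a nonzero abelian subspace of $\g{g}_\alpha$, and the line $\g{a}\cap\g{g}_C$ is contained in $\g{b}$ or orthogonal to $\g{b}$.
\end{enumerate}
Then $\g{s}_{\g{b},\g{v}}$ is a subalgebra, and we write $\s{S}_{\g{b},\g{v}}$ for the corresponding connected group.

\begin{maintheorem}\label{th:foliations}
Let $M$ be a symmetric space of noncompact type.
\begin{enumerate}[\rm (1)]
\item Up to isometric congruence, the polar homogeneous foliations on $M$ are exactly the orbit foliations of the groups $\s{S}_{\g{b},\g{v}}$ with $(\g{b},\g{v})$ admissible.
\item Two admissible pairs $(\g{b},\g{v})$ and $(\g{b}',\g{v}')$ give congruent foliations if and only if some isometry $g$ normalizing $\g{a}$ and $\g{n}$ satisfies $\Ad(g)\g{b}=\g{b}'$ and $\dim(\Ad(g)\g{v}\cap\g{g}_\alpha)=\dim(\g{v}'\cap\g{g}_\alpha)$ for all $\alpha\in\Lambda$.
\end{enumerate}
\end{maintheorem}

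An isometry as in (2) acts on $\g{a}$ through a symmetry of the Dynkin diagram, so there are only finitely many possibilities to check. The main theorem of~\cite{DL26} is the rank one case of Theorem~\ref{th:foliations}. We can also describe all sections and all hyperpolar actions.

\begin{maincorollary}\label{cor:sections}
Each section of a polar action on a symmetric space of noncompact type is a product of a Euclidean space, real hyperbolic spaces and a boundary component. The action given by~\eqref{eq:main} is hyperpolar if and only if no $\g{h}_i$ is zero and those of types {\rm (e)} and {\rm (f)} have cohomogeneity at most one.
\end{maincorollary}

The constructions in Theorem~\ref{th:main} come from earlier work. Formula~\eqref{eq:main} combines the construction in~\cite{BDT} with the canonical extension of Berndt and Tamaru~\cite{BT13}, which preserves polarity~\cite{DV}. The actions (d) were found in~\cite{BT04,BT13}, and (c) appears in~\cite{DDO} for factors of rank one. Family (f) is modeled on~\cite{BB,DDK}; related examples are in~\cite{K20,KDR,DL26}. Our main contribution is that the list is complete. Published classifications of actions on symmetric spaces enter its proof only for reductive algebraic groups acting on irreducible spaces, and Theorem~\ref{th:foliations} does not depend on them. When there are singular orbits, we do not decide which of the listed actions are equivalent to each other.

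The proof starts from the following observation. Take a smallest parabolic subalgebra containing the Lie algebra $\g{h}$ of the acting group, and let $\g{a}_\Phi$ be its split component. The directions of $\g{a}_\Phi$ tangent to a suitable orbit normalize $\g{h}$ for algebraic reasons, while the normal directions lie in every section. Together, these facts force $\g{h}$ to be graded by all of $\g{a}_\Phi$. The slice representation is then reducible, and Dadok's splitting theorem gives strong restrictions on brackets.

The paper is organized as follows. Section~\ref{sec:preliminaries} fixes notation and collects tools. Section~\ref{sec:examples} deals with the examples. In Section~\ref{sec:general} we split an arbitrary polar action into factors, and in Section~\ref{sec:factors} we determine these factors and prove Theorem~\ref{th:main} and its corollaries. Theorem~\ref{th:foliations} is proved in Section~\ref{sec:foliations}.

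\section{Preliminaries}\label{sec:preliminaries}

\subsection{Symmetric spaces of noncompact type}\hfill

We refer to~\cite{Knapp} for structure theory. Let $o=eK$, and let $\g{g}=\g{k}\oplus\g{p}$ be the Cartan decomposition, with Cartan involution $\theta$. Let $\mathcal{B}$ be the invariant symmetric bilinear form on $\g{g}$ that restricts to the metric on $\g{p}\cong T_oM$. Orthogonality refers to the inner product $\langle X,Y\rangle=-\mathcal{B}(X,\theta Y)$, for which $\ad(X)^*=-\ad(\theta X)$.

Let $\Delta$ be the set of restricted roots and $\Delta^+$ the set of positive ones. If $H_\gamma\in\g{a}$ is dual to $\gamma\in\Delta$, then $[\theta X,X]=|X|^2H_\gamma$ for $X\in\g{g}_\gamma$. The Jacobi identity gives
\begin{equation}\label{eq:norm}
|[X,Y]|^2=|[\theta X,Y]|^2-\langle\gamma,\delta\rangle|X|^2|Y|^2,\qquad X\in\g{g}_\gamma,\ Y\in\g{g}_\delta.
\end{equation}
In particular, $[X,Y]\neq0$ if $X,Y\neq0$ and $\langle\gamma,\delta\rangle<0$. We will also use
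\begin{equation}\label{eq:bracket}
[(1-\theta)X,(1-\theta)Y]=(1+\theta)\bigl([X,Y]-[\theta X,Y]\bigr),\qquad X,Y\in\g{g}.
\end{equation}
The simple root spaces generate $\g{n}$.

In rank one, $\g{n}=\g{g}_\alpha\oplus\g{g}_{2\alpha}$. For nonzero $Z\in\g{g}_{2\alpha}$, the map $J_Z=\ad(Z)\circ\theta$ is a nonzero multiple of an orthogonal complex structure on $\g{g}_\alpha$. For nonzero $X\in\g{g}_\alpha$ we have $[X,\g{g}_\alpha]=\g{g}_{2\alpha}$. If $\g{u}\subseteq\g{g}_\alpha$ is abelian, then $(1-\theta)\g{u}$ and $\g{a}\oplus(1-\theta)\g{u}$ are Lie triple systems of constant curvature. Abelian subspaces of $\g{g}_\alpha$ of equal dimension are conjugate under $K_0$. See~\cite[Sections~2 and~3]{DL26} for these facts.

\subsection{Parabolic and algebraic subalgebras}\label{sec:parabolic}\hfill

For $\Phi\subseteq\Lambda$, let $\Delta_\Phi$ be the set of roots in the span of $\Phi$, and put
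\[
\g{a}_\Phi=\bigcap_{\alpha\in\Phi}\ker\alpha,\qquad \g{a}^\Phi=\g{a}\ominus\g{a}_\Phi,\qquad \g{n}_\Phi=\bigoplus_{\gamma\in\Delta^+\setminus\Delta_\Phi}\g{g}_\gamma.
\]
The spaces $\g{g}_\gamma$, $\gamma\in\Delta_\Phi$, generate a semisimple subalgebra $\g{g}_\Phi$. Its simple ideals are the noncompact algebras $\g{g}_C$, where $C$ is a connected component of $\Phi$. We write $\g{p}_\Phi=\g{p}\cap\g{g}_\Phi$, $G_\Phi$ for the connected group of $\g{g}_\Phi$, and $B_\Phi=G_\Phi\cdot o$. The centralizer of $\g{a}_\Phi$ is an orthogonal sum of ideals $\g{z}_\Phi\oplus\g{g}_\Phi\oplus\g{a}_\Phi$ with $\g{z}_\Phi\subseteq\g{k}$. Set $\g{m}_\Phi=\g{z}_\Phi\oplus\g{g}_\Phi$. Every parabolic subalgebra, including $\g{g}$, is conjugate to some
\[
\g{q}_\Phi=\g{m}_\Phi\oplus\g{a}_\Phi\oplus\g{n}_\Phi.
\]
The map $\g{n}_\Phi\times\g{a}_\Phi\times B_\Phi\to M$, $(X,A,p)\mapsto\Exp(X)\Exp(A)\cdot p$, is a diffeomorphism. In these coordinates for $\Theta$, the orbits of the group defined by~\eqref{eq:main} are the products
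\begin{equation}\label{eq:orbits}
\g{n}_\Theta\times(A+V)\times(H_1\cdot p_1)\times\dots\times(H_k\cdot p_k),
\end{equation}
where $H_i$ is the connected group of $\g{h}_i$. They depend only on $V$ and on the orbits of the $H_i$, and they do not change if $\g{z}_\Theta$ is added to~\eqref{eq:main}.

We need three standard facts about subalgebras of a real semisimple Lie algebra.
\begin{enumerate}[\rm ({A}1)]
\item The algebraic hull $\tilde{\g{h}}$ of a subalgebra $\g{h}$ satisfies $[\tilde{\g{h}},\tilde{\g{h}}]=[\g{h},\g{h}]$. It is the semidirect sum of a reductive algebraic subalgebra and an ideal of nilpotent elements. A subalgebra generated by algebraic subalgebras is algebraic~\cite{Borel,OV}.
\item An algebraic subalgebra is reductive if and only if some Cartan involution preserves it~\cite[Chapter~6, Theorem~3.6]{OV}.
\item A subalgebra with a nonzero ideal of nilpotent elements lies in a proper parabolic subalgebra~\cite{BoT}.
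\end{enumerate}

\subsection{Polar actions}\hfill

Let a compact connected group $L$ act polarly on a Euclidean vector space $U$. We use the following properties; see~\cite[Theorem~4]{Dadok} and~\cite[Chapter~2]{BCO}.
\begin{enumerate}[\rm (P1)]
\item If $U=\bigoplus U_j$ is an orthogonal invariant decomposition, then each $U_j$ is polar, and the sections of $U$ are the sums of sections of the $U_j$. Thus any vectors $x_j\in U_j$, one from each summand, lie in a common section. Fixed vectors lie in all sections.
\item In that situation, $L\cdot\sum x_j=\sum L\cdot x_j$. Thus an invariant function is unchanged when $L$ acts on only one of the components.
\item If $y$ is normal to $L\cdot x$ at $x$, then $x$ and $y$ lie in a common section.
\end{enumerate}

Let $H\subseteq G$ be closed and connected; up to orbit equivalence, these are the only groups we need to consider. We always write
\[
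\nu=\{x\in\g{p}:x\perp\g{h}\},\qquad \g{l}=\g{h}\cap\g{k},
\]
and $L$ for the identity component of $H\cap K$. So $\nu$ is the normal space of $H\cdot o$, on which $L$ acts by the slice representation. A Lie triple system $\g{c}\subseteq\g{p}$ generates the $\theta$-invariant subalgebra $\g{g}(\g{c})=[\g{c},\g{c}]\oplus\g{c}$. The following criterion is known~\cite{Gorodski,DDK}; we recall why it holds for every symmetric metric.

\begin{proposition}\label{prop:criterion}
The group $H$ acts polarly if and only if $L$ acts polarly on $\nu$ with a section $\g{c}$ that is a Lie triple system and satisfies $\g{g}(\g{c})\perp\g{h}$. In that case every section $\g{c}$ of $\nu$ has these properties, and $\exp_o\g{c}$ is a section for $H$.
\end{proposition}

\begin{proof}
Let $\g{c}$ be a Lie triple system and $\Sigma=\exp_o\g{c}$. The Killing field of $X\in\g{g}$ is normal to $\Sigma$ at $\Exp(x)\cdot o$, $x\in\g{c}$, exactly when $\mathcal{B}(X,e^{\ad x}\g{c})=0$. The spaces $e^{\ad x}\g{c}$ span $\g{g}(\g{c})$. So this field is normal along all of $\Sigma$ if and only if $X\perp\g{g}(\g{c})$. If $\g{c}$ is a section of $\nu$, then $L\cdot\Sigma=\exp_o\nu$ meets all orbits. Conversely, the tangent space at $o$ of a section for $H$ is a section of $\nu$~\cite{BCO}. Finally, all sections of $\nu$ are conjugate under $L$.
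\end{proof}

For a polar action, a section will from now on mean a section $\g{c}$ of $\nu$, unless we say otherwise. Since $[A,(1-\theta)\xi]=(1+\theta)[A,\xi]$ for $A\in\g{p}$, we have:
\begin{equation}\label{eq:eigen}
\text{if $A,(1-\theta)\xi\in\g{c}$ and $[A,\xi]=a\xi$ with $a\neq0$, then $\xi,\theta\xi\in\g{g}(\g{c})$.}
\end{equation}

Let $\hat H$ be the identity component of the group of elements of $G$ that preserve each $H$-orbit. It is closed and has the same orbits as $H$. We call $H$ \emph{saturated} if $H=\hat H$.

\begin{lemma}\label{lemma:saturated}
Let $H$ act polarly, and let $\g{c}$ be a section. Then $\hat{\g{h}}$ is the largest subalgebra of $\g{g}$ that contains $\g{h}$ and is orthogonal to $\g{g}(\g{c})$.
\end{lemma}

\begin{proof}
The previous proof shows that $\hat{\g{h}}\perp\g{g}(\g{c})$. Let $\g{h}'\supseteq\g{h}$ be a subalgebra orthogonal to $\g{g}(\g{c})$. It is $\Ad(H)$-invariant, so its Killing fields are normal to all the submanifolds $h\cdot\exp_o\g{c}$, $h\in H$. They are therefore tangent to the principal orbits. By density they annihilate all smooth $H$-invariant functions. These functions separate orbits, so $\g{h}'\subseteq\hat{\g{h}}$.
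\end{proof}

\begin{lemma}\label{lemma:geodesic}
If $H$ is polar and saturated, and $[(1+\theta)\g{h},\nu]\subseteq\nu$, then $\theta\g{h}=\g{h}$.
\end{lemma}

\begin{proof}
Let $\g{k}'$ consist of those $T\in\g{k}$ that normalize $\nu$ and are orthogonal to $[\g{c},\g{c}]$ for every section $\g{c}$. The second condition says that the vector field $x\mapsto[T,x]$ on $\nu$ is tangent to the principal $L$-orbits. So $\g{k}'$ is a subalgebra. It contains $(1+\theta)\g{h}$ and normalizes $(1-\theta)\g{h}=\g{p}\ominus\nu$. The identity
\[
[(1-\theta)X,(1-\theta)Y]=2(1+\theta)[X,Y]-[(1+\theta)X,(1+\theta)Y]
\]
shows that $\g{k}'\oplus(1-\theta)\g{h}$ is a subalgebra. By Lemma~\ref{lemma:saturated} it equals $\g{h}$.
\end{proof}

\section{The examples}\label{sec:examples}

\begin{proof}[Proof of Theorem~\textup{\ref{th:main}~(1)}]
We first check that basic subalgebras act polarly, using Proposition~\ref{prop:criterion}. There is nothing to prove for (a) and (e).

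In (b), conjugate the involution so that it commutes with $\theta$. Then $\g{l}\oplus\nu$ is a $\theta$-invariant subalgebra, so the maximal abelian subspaces of $\nu$ are sections. In (c), we may assume that the isomorphism $\varphi\colon\g{g}_1\to\g{g}_2$ commutes with $\theta$. Then $\nu=\{x-c\varphi(x):x\in\g{p}\cap\g{g}_1\}$ for some $c>0$. Restricting $x$ to a maximal abelian subspace gives an abelian section.

The actions (d) have cohomogeneity one~\cite{BT04,BT13}, so they are hyperpolar. For the last two, the slice representations are the standard ones of $\s{SO}(2)$ and $\s{SU}(2)$.

In (f), the group $L\Exp(\g{s}_{\g{b},\g{v}})$ is closed. If $\g{u}$ is a section for $L$ on $\g{v}$, then $\g{c}=\g{b}\oplus(1-\theta)\g{u}$ is a section of $\nu$ and a Lie triple system. Moreover, $[\g{c},\g{c}]\subseteq(1+\theta)(\g{u}+[\theta\g{u},\g{u}])$. This is orthogonal to $\g{s}_{\g{b},\g{v}}$, and also to $\g{l}$ because $[\g{l},\g{u}]\perp\g{u}$.

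Now consider~\eqref{eq:main}. The group is closed by the Langlands decomposition. Its slice representation is the product of those of the $H_i$ with the trivial representation on $\g{a}_\Theta\ominus V$. If $\g{c}_i$ is a section for $H_i$, then
\begin{equation}\label{eq:section}
\g{c}=\g{c}_1\oplus\dots\oplus\g{c}_k\oplus(\g{a}_\Theta\ominus V)
\end{equation}
is a section of $\nu$ and a sum of commuting Lie triple systems. The algebra $\g{g}(\g{c})=\bigoplus\g{g}(\g{c}_i)\oplus(\g{a}_\Theta\ominus V)$ is orthogonal to~\eqref{eq:main}, as required.
\end{proof}

By Lemma~\ref{lemma:saturated}, the orbits in (f) do not change if $L$ is replaced by the largest connected subgroup of $K_0$ with the same orbits on $\g{v}$. So only the partition of $\g{v}$ into $L$-orbits matters. We now list these partitions for $\H\s{H}^n$. This is not needed for Theorems~\ref{th:main} and~\ref{th:foliations}.

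Here $\g{g}_\alpha=\H^{n-1}$, and $K_0=\s{Sp}(n-1)\s{Sp}(1)$ acts on $\g{z}=\g{g}_{2\alpha}\cong\g{sp}(1)$ through $\s{SO}(3)$. For a real subspace $\g{u}\subseteq\g{g}_\alpha$, define $P\colon\g{z}\to\g{so}(\g{u})$ by $\langle P_Z\xi,\eta\rangle=\langle[\xi,\eta],Z\rangle$. Up to a constant, $P$ is the imaginary part of the quaternionic Hermitian form on $\g{u}$. Hence an abstract pair $(\g{u},P)$ occurs in $\H^{n-1}$ exactly when its quaternionic Gram matrix is positive semidefinite of rank at most $n-1$. Below, an \emph{$s$-representation} is the connected linear isotropy group of an irreducible symmetric space.

\begin{proposition}\label{prop:quaternionic}
For $\H\s{H}^n$, the partitions of $\g{v}$ that occur in {\rm (f)} are exactly the orbit partitions of groups $K_1\times\dots\times K_m$ on $\g{v}=\g{u}_1\oplus\dots\oplus\g{u}_m$, where the spaces $\H\g{u}_j$ are mutually orthogonal, and each $K_j\subseteq\s{SO}(\g{u}_j)$, with the map $P$ of $\g{u}_j$, is of one of the following kinds:
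\begin{enumerate}[\rm (1)]
\item $P=0$, and either $\dim\g{u}_j=1$ or $K_j$ is an $s$-representation;
\item $K_j$ is the $s$-representation of a Hermitian space, and $P(\g{z})$ is the center of $\g{k}_j$;
\item $K_j=\s{Sp}(l)$ acts on $\g{u}_j\cong\R^{4l}$, and $P\neq0$ takes values in its centralizer $\g{sp}(1)$;
\item $K_j$ is the $s$-representation of $S^3$ or of a space of rank at least two, and $P$ is a nonzero multiple of an isomorphism onto an ideal of $\g{k}_j$.
\end{enumerate}
The only further restriction is this: if one summand is of kind {\rm (4)}, then each of the others is of kind {\rm (1)}, or of kind {\rm (3)} with $P$ a multiple of a Lie algebra isomorphism.
\end{proposition}

The summands whose orbits are spheres are the protohomogeneous subspaces of~\cite{DDR}.

\begin{proof}
Decompose $\g{v}$ orthogonally into irreducible $L$-modules $\g{u}_j$. By (P1) they commute with each other, so their quaternionic spans are orthogonal. By (P2) the orbits are products. Fix a summand $\g{u}=\g{u}_j$, and note that $P$ is $L$-equivariant. If $P=0$, Dadok's theorem~\cite{Dadok} gives (1). Assume $P\neq0$.

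Suppose that $L$ has cohomogeneity at least two on $\g{u}$. By~\cite{Dadok,EH}, the largest connected subgroup $K_j\subseteq\s{SO}(\g{u})$ with the same orbits is an $s$-representation. Moreover, the Lie algebra of a proper connected closed subgroup with these orbits arises from $\g{k}_j$ by deleting the center, or by replacing an ideal $\g{so}(7)$ or $\g{so}(8)$ with $\g{g}_2$ or $\g{spin}(7)$, respectively~\cite{EH}. Consequently, for any compact group with these orbits:
\begin{itemize}
\item[$(*)$] its Lie algebra contains all three-dimensional simple ideals of $\g{k}_j$, and its invariant subspaces in $\g{k}_j$ of dimension at most three are ideals.
\end{itemize}
Since sections are abelian, each $P_Z$ is tangent to the orbits, so $P(\g{z})\subseteq\g{k}_j$. By $(*)$, $P(\g{z})$ is the center or a three-dimensional simple ideal. With equivariance, this gives (2) or (4).

Suppose instead that $L$ is transitive on the unit sphere of $\g{u}$. Dimensions $2$ and $3$ give (2) and (4). In higher dimension, we claim that $P(\g{z})$ commutes with a group transitive on the sphere. We use the classification of such groups. If $\dim\g{u}\geq5$, the image of $L$ has a transitive simple normal subgroup of dimension greater than three, which must act trivially on $P(\g{z})$. If $\dim\g{u}=4$, the image contains a simple factor of $\s{SO}(4)$, and $P(\g{z})$ either commutes with this factor or equals its Lie algebra. This proves the claim. By Schur's lemma the commutant is $\C$ or $\H$, which gives (2) or (3).

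Assume that $\g{u}_1$ is of kind (4). Then $L\to\s{SO}(\g{z})$ is onto, so each $P$ is zero or a homothety onto its image. It remains to exclude a second summand $\g{u}_2$ of kind (4). For regular $x_j\in\g{u}_j$, (P2) gives $\g{l}=\g{l}_{x_1}+\g{l}_{x_2}$. Proper subalgebras of $\g{so}(3)$ have dimension at most one, so one of these isotropy algebras, say $\g{l}_{x_1}$, maps onto $\g{so}(\g{z})$. Then the identity component of the kernel of $L\to\s{SO}(\g{z})$ is transitive on the principal orbit $L\cdot x_1$, and so has the same orbits as $L$ on $\g{u}_1$. But it centralizes the ideal $P(\g{z})$. This contradicts $(*)$, which clearly holds for $S^3$ as well.

Conversely, take data as in the statement. If kind (4) is absent, let $\prod K_j$ act trivially on $\g{z}$. If $\g{u}_1$ is of kind (4), let a finite cover of $K_1$ act also on $\g{z}$, and through $\s{Sp}(1)$ on the summands of kind (3), so that all the maps $P$ are equivariant. This does not change the orbits in $\g{v}$. Each group element now preserves the Hermitian form on $\g{v}$ up to an automorphism of $\H$, so by Witt's theorem it extends to an element of $K_0$. The sections are abelian because each $P_Z$ is tangent to the orbits.
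\end{proof}

\section{General results}\label{sec:general}

Throughout this section, $H\subseteq G$ is closed, connected, saturated and polar.

\subsection{A normal form}\hfill

\begin{proposition}\label{prop:normal}
After conjugation in $G$, there is $\Phi\subseteq\Lambda$ such that
\begin{equation}\label{eq:normal}
\g{h}=\g{r}\oplus(\g{a}_\Phi\ominus\g{b})\oplus\g{w},
\end{equation}
where $\g{r}\subseteq\g{m}_\Phi$ is a $\theta$-invariant subalgebra that centralizes no nonzero vector of $\g{p}_\Phi$, $\g{b}$ is a subspace of $\g{a}_\Phi$, and $\g{w}\subseteq\g{n}_\Phi$ is normalized by $\g{a}_\Phi$.
\end{proposition}

\begin{proof}
Choose a parabolic subalgebra of least dimension containing $\g{h}$, and conjugate it to $\g{q}_\Phi$. By (A1), write the algebraic hull as $\tilde{\g{h}}=\g{e}\oplus\g{u}\subseteq\g{q}_\Phi$, with $\g{e}$ reductive algebraic and $\g{u}$ an ideal of nilpotent elements. The group $AN$ normalizes $\g{q}_\Phi$ and is transitive on $M$. So by (A2) we may assume $\theta\g{e}=\g{e}$, and then $\g{e}\subseteq\g{q}_\Phi\cap\theta\g{q}_\Phi=\g{m}_\Phi\oplus\g{a}_\Phi$.

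Let $\g{r}$ and $\g{a}_1$ be the projections of $\g{h}$ to $\g{m}_\Phi$ and $\g{a}_\Phi$. By minimality of $\g{q}_\Phi$, the projection of $\g{h}$ to $\g{g}_\Phi$ lies in no proper parabolic subalgebra of $\g{g}_\Phi$. Hence $\g{u}\subseteq\g{n}_\Phi$ by (A3). Also, $\g{r}$ centralizes no nonzero vector of $\g{p}_\Phi$, since the centralizer of such a vector lies in a proper parabolic subalgebra. Therefore the center of $\g{e}$ is the sum of a subspace $\g{t}\subseteq\g{k}$ and a subspace of $\g{a}_\Phi$. It follows that $\g{r}\oplus\g{a}_1\subseteq\g{e}$ and, by (A1), that $[\g{e},\g{e}]\subseteq\g{h}\cap\g{r}$ and $\g{r}\subseteq[\g{e},\g{e}]\oplus\g{t}$. Thus
\[
\theta\g{r}=\g{r},\qquad \g{r}\subseteq\g{h}+\g{k},\qquad [\g{r}\oplus\g{a}_1,\g{h}]\subseteq\g{h}.
\]
In particular, $\g{h}'=\g{h}+\g{r}$ is a subalgebra.

Put $\g{b}=\g{a}_\Phi\ominus\g{a}_1$ and $\g{w}=[\g{a}_\Phi,\g{h}]\subseteq\g{n}_\Phi$. We have $\g{b}\subseteq\nu$, and $L$ fixes $\g{b}$ pointwise because $\g{l}\subseteq\g{k}\cap\g{q}_\Phi\subseteq\g{m}_\Phi$. So $\g{b}$ lies in every section $\g{c}$. Then $\ad(\g{b})$ preserves $\g{g}(\g{c})$ and its orthogonal complement, which gives $[\g{b},\g{h}]\perp\g{g}(\g{c})$. Since $[\g{a}_1,\g{h}]\subseteq\g{h}$, we conclude that
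\[
\g{w}\perp\g{g}(\g{c})\quad\text{for every section $\g{c}$.}
\]

The sections cover $\nu$, so $\g{w}\subseteq\g{g}\ominus\nu=\g{h}+\g{k}$. Write $X\in\g{w}$ as $Y+T$ with $Y\in\g{h}$ and $T\in\g{k}$. Then $T\in\g{m}_\Phi$, and $-T$ is the $\g{m}_\Phi$-component of $Y$, so $T\in\g{r}$. Hence $\g{w}\subseteq\g{h}'$, which means that $\g{a}_\Phi$ normalizes $\g{h}'$. Decomposing into weight spaces gives $\g{h}'=\g{r}\oplus\g{a}_1\oplus\g{w}$.

Finally, $\g{h}'\subseteq\g{h}+\g{k}$ is orthogonal to $\g{c}$, and $\g{h}'=\g{h}+\g{a}_1+\g{w}$ is orthogonal to $[\g{c},\g{c}]$. Lemma~\ref{lemma:saturated} yields $\g{h}'=\g{h}$.
\end{proof}

Assume~\eqref{eq:normal} from now on. Let $\g{v}=\g{n}_\Phi\ominus\g{w}$. This space is invariant under $\g{r}\oplus\g{a}_\Phi$, and we denote its $\g{a}_\Phi$-weight spaces by $\g{v}^\lambda$. With $\nu_0=\nu\cap\g{p}_\Phi$, we have an orthogonal $L$-invariant decomposition
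\begin{equation}\label{eq:nu}
\nu=\nu_0\oplus\g{b}\oplus\bigoplus_\lambda(1-\theta)\g{v}^\lambda.
\end{equation}

\begin{lemma}\label{lemma:ideal}
The following assertions hold.
\begin{enumerate}[\rm (i)]
\item If $\lambda\neq\mu$, then $[\g{v}^\lambda,\g{v}^\mu]\subseteq\g{v}^{\lambda+\mu}$.
\item Both $\g{v}$ and $\g{w}$ are $\g{g}_\Phi$-invariant, and $\g{w}$ is an ideal of $\g{a}\oplus\g{n}$.
\item Every simple ideal of $\g{g}_\Phi$ that acts nontrivially on $\g{v}$ is contained in $\g{r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi\in\g{v}^\lambda$ and $\eta\in\g{v}^\mu$ with $\lambda\neq\mu$. By (P1) and~\eqref{eq:bracket}, $(1+\theta)([\xi,\eta]-[\theta\xi,\eta])$ is orthogonal to $\g{h}$. Its four terms have the distinct weights $\pm\lambda\pm\mu$, and $\g{h}$ is a sum of weight spaces. So each term is orthogonal to $\g{h}$. This proves (i), and shows that $[\theta\xi,\eta]\perp\g{w}$. The latter also holds for $\lambda=\mu$, because then $[\theta\xi,\eta]$ has weight zero. Therefore $\langle[\xi,X],\eta\rangle=-\langle X,[\theta\xi,\eta]\rangle=0$ for all $X\in\g{w}$ and $\xi,\eta\in\g{v}$. That is, $[\g{v},\g{w}]\subseteq\g{w}$.

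For $A\in\nu_0$ and $\xi\in\g{v}$, (P1) gives $(1+\theta)[A,\xi]\perp\g{h}$, so $[A,\xi]\in\g{v}$. Thus $\g{p}_\Phi=\nu_0\oplus(\g{r}\cap\g{p})$ preserves $\g{v}$, and hence $\g{w}$. Since $\g{p}_\Phi$ generates $\g{g}_\Phi$, and $\g{a}\oplus\g{n}\subseteq\g{g}_\Phi\oplus\g{a}_\Phi\oplus\g{v}\oplus\g{w}$, we obtain (ii).

For (iii), let $\g{j}$ be the sum of the simple ideals in question. It acts faithfully on $\g{v}$. We must show that the $\g{j}$-component of each $A\in\nu_0$ is zero, for then $\g{j}\cap\g{p}\subseteq\g{r}$. Apply (P2) to the invariant function $\langle[A,\xi],\xi\rangle$ on $\nu_0\oplus\g{v}$. It shows that the symmetric operator $\ad(A)|_{\g{v}}$ is constant along the $L$-orbit of $A$. So averaging over $L$ does not change the $\g{j}$-component of $A$, and we may assume that $L$ fixes $A$.

The eigenspaces of $\ad(A)|_{\g{v}}$ are then $L$-invariant. Let $\xi$ and $\eta$ be eigenvectors with different eigenvalues, that of $\xi$ being nonzero. By (P1), some section $\g{c}$ contains $A$, $(1-\theta)\xi$ and $(1-\theta)\eta$. By~\eqref{eq:eigen}, $\theta\xi\in\g{g}(\g{c})$. So for $R\in\g{r}$,
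\[
0=\langle[\theta\xi,(1-\theta)\eta],R\rangle=\langle[\theta\xi,\eta],R\rangle=\langle\eta,[R,\xi]\rangle.
\]
As $\theta\g{r}=\g{r}$, we also have $\langle[R,\eta],\xi\rangle=0$. Hence $\g{r}$ preserves the eigenspaces, and $[\g{r},A]$ acts trivially on $\g{v}$. Thus the $\g{j}$-component of $A$ commutes with $\g{r}$, and it vanishes by Proposition~\ref{prop:normal}.
\end{proof}

\subsection{Splitting the action}\hfill

By Lemma~\ref{lemma:ideal}~(ii), $\g{v}$ and $\g{w}$ are the sums of the spaces $\g{v}_\gamma=\g{v}\cap\g{g}_\gamma$ and $\g{w}_\gamma=\g{w}\cap\g{g}_\gamma$. Define
\[
\Theta=\Phi\cup\{\alpha\in\Lambda:\g{v}_\alpha\neq0\}.
\]
The ideal $\g{w}$ contains $\g{g}_\alpha$ for all $\alpha\in\Lambda\setminus\Theta$. So it contains $\g{n}_\Theta$, and $\g{v}\subseteq\g{g}_\Theta$.

\begin{lemma}\label{lemma:dichotomy}
Let $C$ be a connected component of $\Theta$ not contained in $\Phi$. Then $\g{g}_{C\cap\Phi}\subseteq\g{r}$. Moreover, either $\g{a}^C\subseteq\g{h}$, or else $C\cap\Phi=\emptyset$ and $\g{a}^C\subseteq\g{b}$.
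\end{lemma}

\begin{proof}
Each component $D$ of $C\cap\Phi$ is adjacent to some $\alpha\in C\setminus\Phi$. Then $\g{a}^D$ acts nontrivially on $\g{v}_\alpha$, so $\g{g}_D\subseteq\g{r}$ by Lemma~\ref{lemma:ideal}~(iii). In particular, $\nu_0\subseteq\g{g}_{\Phi\setminus C}$ is orthogonal to $\g{a}^C$. If also $\g{b}\perp\g{a}^C$, then $\g{a}^C\subseteq(\g{r}\cap\g{p})\oplus(\g{a}_\Phi\ominus\g{b})\subseteq\g{h}$.

Otherwise some $\alpha\in C$ does not vanish on $\g{b}$. Then $\alpha\notin\Phi$, so there is a unit vector $\xi\in\g{v}_\alpha$. Take a section $\g{c}$ through $(1-\theta)\xi$. By~\eqref{eq:eigen}, $H_\alpha=[\theta\xi,\xi]\in\g{g}(\g{c})\cap\g{p}\subseteq\nu$, and~\eqref{eq:nu} gives $H_\alpha\in\g{b}$. So no neighbor of $\alpha$ in $C$ vanishes on $\g{b}$. As $C$ is connected, repeating the argument gives the second alternative.
\end{proof}

\begin{lemma}\label{lemma:diagonal}
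A noncompact simple ideal $\g{s}$ of $\g{r}$ either lies in a simple ideal of $\g{g}_\Phi$, or is the graph of an isomorphism between two simple ideals of $\g{g}_\Phi$.
\end{lemma}

\begin{proof}
The algebra $\g{r}$ is reductive with center in $\g{k}$. Its noncompact simple ideals are $\theta$-invariant and lie in $\g{g}_\Phi$, and their sum contains $\g{r}\cap\g{p}$. For a component $D$ of $\Phi$, let $\pi_D$ be the projection onto $\g{g}_D$, and put $\bar{\g{s}}=\bigoplus_D\pi_D(\g{s})$. For different $\g{s}$, these semisimple $\theta$-invariant algebras commute, and so are orthogonal. Hence
\[
U=(\bar{\g{s}}\ominus\g{s})\cap\g{p}\subseteq\nu,\qquad
\g{p}_D=(\nu\cap\g{p}_D)\oplus\bigoplus_{\g{s}'}\pi_D(\g{s}'\cap\g{p}),
\]
where $\g{s}'$ runs over the noncompact simple ideals of $\g{r}$.

Suppose that $\g{s}$ has $m$ nonzero projections. Then the $L$-module $U$ is a sum of $m-1$ copies of the nontrivial irreducible module $\g{s}\cap\g{p}$. If $\phi$ were an isomorphism between two orthogonal copies, the invariant function $\langle\phi(x),y\rangle$ would contradict (P2). So $m\leq2$.

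Let $m=2$, with components $D$ and $D'$. By Schur's lemma there is $c>0$ such that $U$ consists of the vectors $u=\pi_Dx-c\,\pi_{D'}x$ with $x\in\g{s}\cap\g{p}$. By (P1), any $y\in\nu\cap\g{p}_D$ lies in a common section with $u$. Therefore
\[
0=\langle[y,[y,u]],x\rangle=|[y,\pi_Dx]|^2.
\]
The decomposition of $\g{p}_D$ now shows that $\g{p}_D$ normalizes $\pi_D(\g{s})$. So $\pi_D(\g{s})$ is an ideal and equals $\g{g}_D$. The same holds for $D'$.
\end{proof}

In the second case of Lemma~\ref{lemma:diagonal}, we say that $D$ and $D'$ are \emph{paired}. The ideal of $\g{r}$ complementary to $\g{s}$ commutes with $\g{s}$, so it projects trivially to $\g{g}_D\oplus\g{g}_{D'}$. By Lemma~\ref{lemma:dichotomy}, $D$ and $D'$ are components of $\Theta$. Partition $\Theta$ into sets $\Theta_1,\dots,\Theta_k$, each of which is the union of a pair or a single unpaired component.

\begin{proposition}\label{prop:splitting}
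With $\g{h}_i=\g{h}\cap\g{g}_{\Theta_i}$ and $V=\g{h}\cap\g{a}_\Theta$, we have
\[
\g{h}=\g{z}_\Theta\oplus\g{h}_1\oplus\dots\oplus\g{h}_k\oplus V\oplus\g{n}_\Theta.
\]
Each $\g{h}_i$ is the Lie algebra of a closed, saturated and polar subgroup of $I^0(B_{\Theta_i})$.
\end{proposition}

\begin{proof}
Each of $\nu_0$, $\g{b}$ and $\g{v}$ is the sum of its intersections with $\g{a}_\Theta$ and the $\g{g}_{\Theta_i}$. For $\nu_0$ this follows from Lemma~\ref{lemma:diagonal}, for $\g{b}$ from Lemma~\ref{lemma:dichotomy}, and for $\g{v}$ from its root space decomposition. By (P1), a section has the form $\g{c}=(\g{b}\cap\g{a}_\Theta)\oplus\bigoplus\g{c}_i$, where $\g{c}_i$ is a section of $\nu\cap\g{g}_{\Theta_i}$. Thus
\[
\g{g}(\g{c})=(\g{b}\cap\g{a}_\Theta)\oplus\bigoplus_i\g{g}(\g{c}_i).
\]
Since $\g{h}\subseteq\g{q}_\Theta$, the sum of $\g{z}_\Theta\oplus\g{n}_\Theta$ and the projections of $\g{h}$ to $\g{a}_\Theta$ and to each $\g{g}_{\Theta_i}$ is a subalgebra containing $\g{h}$. It is orthogonal to $\g{g}(\g{c})$, so it equals $\g{h}$ by Lemma~\ref{lemma:saturated}.

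The group $H\cap G_{\Theta_i}$ is closed, and $G_{\Theta_i}\to I^0(B_{\Theta_i})$ is a finite covering. So $\g{h}_i$ defines a closed group, which is polar with section $\g{c}_i$ by Proposition~\ref{prop:criterion}. If it were not saturated, we could enlarge $\g{h}_i$, and hence $\g{h}$, keeping orthogonality to $\g{g}(\g{c})$. This would contradict Lemma~\ref{lemma:saturated}.
\end{proof}

\section{Polar actions on the irreducible factors}\label{sec:factors}

A pair of components gives a basic subalgebra of type (c). For the remaining factors we prove:

\begin{proposition}\label{prop:factors}
If $\Theta_i$ is connected, then $\g{h}_i$ is $\theta$-invariant and algebraic, or is of type {\rm (f)}, or has the same orbits as one of the two nonreductive subalgebras in {\rm (d)}.
\end{proposition}

Intersecting the summands of~\eqref{eq:normal} with $\g{g}_{\Theta_i}$ gives a decomposition of the same form for $\g{h}_i$, relative to $\Phi\cap\Theta_i$. So we replace $M$ by $B_{\Theta_i}$, and assume that $M$ is irreducible and $\Theta=\Lambda$.

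By Lemma~\ref{lemma:dichotomy}, $\g{b}$ is $0$ or $\g{a}_\Phi$. If $\g{w}=0$, then $\g{h}=[\g{r},\g{r}]+\g{l}+(\g{a}_\Phi\ominus\g{b})$ is $\theta$-invariant. It is also algebraic, because semisimple subalgebras, Lie algebras of compact subgroups, and $\g{a}_\Phi$ are algebraic. Hence, in \S\S\ref{sec:rank-one}--\ref{sec:tangent} we assume $\g{w}\neq0$. Then $\Phi\neq\Lambda$, we have $\g{v}_\alpha\neq0$ for all $\alpha\in\Lambda\setminus\Phi$, and Lemma~\ref{lemma:dichotomy} leaves two cases, according to whether $\g{a}$ is tangent or normal to $H\cdot o$:
\begin{itemize}
\item[(T)] $\g{g}_\Phi+\g{a}\subseteq\g{h}$ and $\nu=(1-\theta)\g{v}$;
\item[(N)] $\Phi=\emptyset$ and $\nu=\g{a}\oplus(1-\theta)\g{v}$.
\end{itemize}

\begin{lemma}\label{lemma:noncommuting}
In case {\rm (T)} we have $[\g{v},\g{w}]\neq0$.
\end{lemma}

\begin{proof}
Suppose $[\g{v},\g{w}]=0$. For $X\in\g{w}$ and $\xi\in\g{v}$ we then have $[(1+\theta)X,(1-\theta)\xi]=[\theta X,\xi]+[\theta\xi,X]$. The inner product of this vector with $Y\in\g{h}$ is
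\[
-\langle\xi,[X,Y]\rangle-\langle X,[\xi,Y]\rangle=0,
\]
because $[X,Y]\in\g{w}$ and $[\xi,Y]\in\g{v}$. So $(1+\theta)\g{h}=\g{l}\oplus(1+\theta)\g{w}$ normalizes $\nu$. Lemma~\ref{lemma:geodesic} gives $\theta\g{w}\subseteq\g{h}\subseteq\g{q}_\Phi$, which contradicts $\g{w}\neq0$.
\end{proof}

\subsection{The case of rank one}\label{sec:rank-one}\hfill

Here $\Phi=\emptyset$ and $\g{h}=\g{l}\oplus\g{s}_{\g{b},\g{v}}$ with $L\subseteq K_0$. Suppose $\g{g}_{2\alpha}\subseteq\g{w}$, so that $\g{v}\subseteq\g{g}_\alpha$. If $\xi$ and $\eta$ lie in a section for $L$ on $\g{v}$, then $[\xi,\eta]$ is the $\g{g}_{2\alpha}$-component of $[(1-\theta)\xi,(1-\theta)\eta]$, which is orthogonal to $\g{h}$. So $[\xi,\eta]=0$, and $\g{h}$ is of type (f).

Suppose instead that there is a nonzero $Z\in\g{v}_{2\alpha}$. Since $\g{w}$ is an ideal not containing $\g{g}_{2\alpha}$, we have $\g{w}_\alpha=0$. So $\g{w}$ is central in $\g{n}$, and Lemma~\ref{lemma:noncommuting} puts us in case (N). Let $\xi\in\g{g}_\alpha$ lie on a principal $L$-orbit, and choose a section $\g{c}$ containing $(1-\theta)\xi$ and $(1-\theta)Z$. By~\eqref{eq:eigen}, $Z\in\g{g}(\g{c})$, and the normal space of $L\cdot\xi$ in $\g{g}_\alpha$ is $\g{g}(\g{c})\cap\g{g}_\alpha$. This space is $J_Z$-invariant. Hence the principal $L$-orbits are compact connected complex submanifolds of the vector space $\g{g}_\alpha$, so they are points. Then $\g{g}(\g{c})$ contains $\g{g}_\alpha$, and therefore $\g{n}$. This contradicts $\g{w}\neq0$.

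\subsection{The case (N) in higher rank}\hfill

We show that this case does not occur. Let $\alpha,\beta\in\Lambda$ be adjacent, $\xi\in\g{v}_\alpha$, $0\neq\eta\in\g{v}_\beta$ and $k\in L$. By (P2), $\langle[\Ad(k)\xi-\xi,\eta],\zeta\rangle=0$ for all $\zeta\in\g{v}_{\alpha+\beta}$. By Lemma~\ref{lemma:ideal}~(i) the bracket vanishes, and~\eqref{eq:norm} gives $\Ad(k)\xi=\xi$. The spaces $\g{v}_\alpha$, $\alpha\in\Lambda$, generate the Lie algebra $\g{n}/\g{w}\cong\g{v}$. So $L$ acts trivially on $\nu$, and $\nu$ is a section.

Put $\g{w}_{-\gamma}=\theta\g{w}_\gamma$ for $\gamma\in\Delta^+$. By~\eqref{eq:eigen}, $\g{g}(\nu)$ contains $\g{v}\oplus\theta\g{v}$. Thus, for every $\gamma\in\Delta$, $\g{w}_\gamma$ is the part of $\g{g}_\gamma$ orthogonal to $\g{g}(\nu)$. The reflection in a simple root $\alpha$ is induced by an element of $\Exp((1+\theta)\g{v}_\alpha)$, which normalizes $\g{g}(\nu)$. So each element $\sigma$ of the Weyl group has a representative that maps $\g{w}_\gamma$ to $\g{w}_{\sigma\gamma}$ for all $\gamma$. Any two nonproportional roots can be made simultaneously positive by the Weyl group, and $\g{w}$ is an ideal of $\g{n}$. Therefore
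\[
[\g{w}_\gamma,\g{g}_\delta]\perp\g{g}(\nu)\quad\text{whenever $\gamma,\delta\in\Delta$ are not proportional.}
\]

Take a unit vector $X\in\g{w}_\gamma$ for some $\gamma\in\Delta^+$. As $\Delta$ is irreducible of rank at least two, some $\alpha\in\Lambda$ is neither proportional nor orthogonal to $\gamma$. For $0\neq\xi\in\g{v}_\alpha$,
\[
\langle\gamma,\alpha\rangle\xi=[[\theta X,X],\xi]=[\theta X,[X,\xi]]-[X,[\theta X,\xi]].
\]
The left side is a nonzero element of $\g{g}(\nu)$, while the right side is orthogonal to $\g{g}(\nu)$. This is a contradiction.

\subsection{The case (T) in higher rank}\label{sec:tangent}\hfill

In cohomogeneity one this case corresponds to the nilpotent construction problem, solved in~\cite{SS}. As in that paper, most candidates are excluded because $H\cdot o$ would be totally geodesic; here that is the role of Lemma~\ref{lemma:noncommuting}.

\begin{lemma}
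The set $\Lambda\setminus\Phi$ has exactly one element.
\end{lemma}

\begin{proof}
Otherwise the Dynkin diagram contains a path $\alpha,\alpha_1,\dots,\alpha_s,\beta$, with $s\geq0$, whose ends lie outside $\Phi$ and whose interior vertices lie in $\Phi$. Let $\gamma=\alpha+\alpha_1+\dots+\alpha_s$. By~\eqref{eq:norm} and the $\g{g}_\Phi$-invariance of $\g{v}$, we have $\g{v}_\gamma\neq0$. Also, $\langle\gamma,\beta\rangle<0$ and $\beta-\gamma$ is not a root.

Take nonzero $\xi\in\g{v}_\gamma$ and $\eta\in\g{v}_\beta$. Then $\zeta=[\xi,\eta]$ is nonzero, and it lies in $\g{v}$ by Lemma~\ref{lemma:ideal}~(i). The three vectors have different $\g{a}_\Phi$-weights, so their images under $1-\theta$ lie in a common section $\g{c}$. By~\eqref{eq:bracket}, $\g{g}(\g{c})$ also contains $(1+\theta)\zeta$. So it contains $[\theta\zeta,\zeta]=|\zeta|^2H_{\gamma+\beta}$, contradicting $\g{a}\subseteq\g{h}$.
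\end{proof}

Write $\Lambda\setminus\Phi=\{\alpha\}$, and call the coefficient of $\alpha$ in a root its \emph{level}. The $\g{a}_\Phi$-weight spaces of $\g{n}_\Phi$ are the sums $\g{n}^j=\g{v}^j\oplus\g{w}^j$ of the root spaces of level $j\geq1$. Since the simple root spaces generate $\g{n}$, the $\g{g}_\Phi$-module $\g{n}^1$ is generated by $\g{g}_\alpha$, and $\g{n}^{j+1}=[\g{n}^1,\g{n}^j]$. As $\alpha$ has a neighbor in $\Phi$, we get $[\g{g}_\Phi,\g{n}^1]=\g{n}^1$. So $\g{n}^1$ has no trivial $\g{g}_\Phi$-submodule, and $[\g{p}_\Phi,\g{v}^1]=\g{v}^1$.

\begin{lemma}
We have $\g{v}\subseteq\g{n}^1$.
\end{lemma}

\begin{proof}
Let $\omega\colon\g{v}^1\times\g{v}^1\to\g{v}^2$ be the bracket followed by orthogonal projection. It is $\g{g}_\Phi$-equivariant, and its image spans $\g{v}^2$ because $\g{w}$ is an ideal. We abbreviate $[A,\xi]$ to $A\xi$ for $A\in\g{p}_\Phi$.

For $\xi\in\g{v}^1$ and $\zeta\in\g{v}^2$, the vectors $x=(1-\theta)\xi$ and $z=(1-\theta)\zeta$ lie in a common section. Since $\g{p}_\Phi\subseteq\g{h}$,
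\[
0=\langle[x,[x,z]],A\rangle=\langle z,[x,[x,A]]\rangle=2\langle\zeta,[A\xi,\xi]\rangle.
\]
Thus $\omega(A\xi,\xi)=0$. Polarizing gives $\omega(A\xi,\eta)=\omega(\xi,A\eta)$, and then equivariance gives
\[
A\,\omega(\xi,\eta)=2\omega(A\xi,\eta)=2\omega(\xi,A\eta).
\]
Hence $AA'\omega(\xi,\eta)=4\omega(A\xi,A'\eta)=A'A\,\omega(\xi,\eta)$ for $A,A'\in\g{p}_\Phi$. So the semisimple algebra $\g{g}_\Phi$ acts on $\g{v}^2$ by commuting operators, and therefore trivially. It follows that $\omega(A\xi,\eta)=0$. Since $[\g{p}_\Phi,\g{v}^1]=\g{v}^1$, we get $\omega=0$. So $\g{n}^2\subseteq\g{w}$, and then $\g{n}^j\subseteq\g{w}$ for all $j\geq2$.
\end{proof}

\begin{lemma}
We have $\g{v}=\g{n}^1$.
\end{lemma}

\begin{proof}
If $\Delta$ has type $\s{G}_2$, then $\g{n}^1$ is an irreducible $\g{g}_\Phi$-module and we are done. Assume that $\Delta$ has another type and that $\g{w}^1\neq0$. Then $\g{w}_\alpha\neq0$, since $\g{g}_\alpha$ generates $\g{n}^1$.

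Let $\gamma\neq\delta$ be roots of level one, $\xi\in\g{v}_\gamma$ and $X\in\g{w}_\delta$. The vector $[\theta\xi,X]$ lies in $\g{g}_\Phi$. It is also orthogonal to $\g{g}_\Phi$, because $[\g{g}_\Phi,\xi]\perp X$. So it vanishes, and~\eqref{eq:norm} becomes
\begin{equation}\label{eq:vw}
|[\xi,X]|^2=-\langle\gamma,\delta\rangle|\xi|^2|X|^2.
\end{equation}
If $\beta$ is a neighbor of $\alpha$, then $\g{v}_{\alpha+\beta}\supseteq[\g{g}_\beta,\g{v}_\alpha]\neq0$. So~\eqref{eq:vw} gives $\langle\alpha+\beta,\alpha\rangle\leq0$, which means that $\beta$ is longer than $\alpha$. As this holds for every neighbor, $\Delta$ has type $\s{B}_r$ or $\s{BC}_r$, with $\alpha=e_r$ in the usual notation.

The roots of level one are then the orthogonal roots $e_1,\dots,e_r$, and $\g{n}^3=0$. By~\eqref{eq:vw}, $[\g{v}_{e_j},\g{w}_{e_i}]=0$ for $i\neq j$. Now let $\xi\in\g{v}_{e_i}$ and $X\in\g{w}_{e_i}$, and choose a unit vector $Y\in\g{g}_{e_j-e_i}$ with $j\neq i$. Then $[[Y,\xi],X]=0$. Since $2e_i-e_j$ is not a root, $\theta Y$ commutes with $\xi$ and $X$. Applying $\ad(\theta Y)$ therefore gives $\langle e_j-e_i,e_i\rangle[\xi,X]=0$. So $[\g{v},\g{w}]=0$, contradicting Lemma~\ref{lemma:noncommuting}.
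\end{proof}

\begin{proof}[End of the proof of Proposition~\textup{\ref{prop:factors}}]
We now have $\g{w}=[\g{n}_\Phi,\g{n}_\Phi]$, and Lemma~\ref{lemma:noncommuting} gives $\g{n}^3\neq0$. So $\Delta$ is exceptional, and some root is a sum of three roots of level one.

Suppose that $\Delta$ is not of type $\s{G}_2$. Then the ratio of the squared lengths of two roots is at most $2$. Hence two of the three summands, say $\gamma$ and $\delta$, satisfy $\langle\gamma,\delta\rangle<0$, and $\delta-\gamma$ is too long to be a root. Take nonzero $\xi\in\g{g}_\gamma$ and $\eta\in\g{g}_\delta$. Then $[\theta\xi,\eta]=0$, so $\eta\perp[\g{l},\xi]$. By (P3) and~\eqref{eq:bracket}, $(1+\theta)[\xi,\eta]\perp\g{h}$. This is impossible, since $0\neq[\xi,\eta]\in\g{w}$.

So $\Delta$ has type $\s{G}_2$, and $\alpha$ is short because $\g{n}^3\neq0$. Then $\g{h}$ contains the subalgebra $\g{g}_\Phi\oplus\g{a}_\Phi\oplus[\g{n}_\Phi,\g{n}_\Phi]$ from (d). For both, the orbits are $H\cdot o$ and the tubes around it.
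\end{proof}

\subsection{End of proof}\hfill

One more lemma is needed for the $\theta$-invariant factors.

\begin{lemma}\label{lemma:trivial-slice}
Let $M$ be irreducible, and let $H$ act polarly with $\theta\g{h}=\g{h}$ and $0\neq\nu\neq\g{p}$. If $L$ acts trivially on $\nu$, then $M$ is a real hyperbolic space.
\end{lemma}

\begin{proof}
Put $\tau=\g{h}\cap\g{p}$. Here $\nu$ is a section, and $[\tau,\tau]\subseteq\g{l}$ centralizes $\nu$. The algebra $[\nu,\nu]$ preserves $\tau$ and is orthogonal to $[\tau,\tau]$, so it centralizes $\tau$.

Let $\g{a}'$ be maximal abelian in $\nu$. Its centralizer in $\g{p}$ is $\g{a}'\oplus\tau_0$ with $\tau_0\subseteq\tau$, because $\ad(A)^2$ preserves $\nu$ and $\tau$ for $A\in\g{a}'$. The conjugates of $\g{a}'$ under the group of $[\nu,\nu]$ cover $\nu$, so $[\tau_0,\nu]=0$. Moreover, $\tau_0$ is $[\tau,\tau]$-invariant. Hence $|[x,y]|^2=\langle[x,[x,y]],y\rangle=0$ for $x\in\tau_0$ and $y\in\tau\ominus\tau_0$. Thus $\tau_0$ commutes with $\g{p}\ominus\tau_0$, which implies that it is $\g{k}$-invariant. By irreducibility $\tau_0=0$, and we may take $\g{a}=\g{a}'\subseteq\nu$.

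Each root space is now the sum of its intersections with $\g{g}(\nu)$ and $\g{g}(\nu)^\perp$. As $\tau\neq0$, there is a nonzero $X\in\g{g}_\gamma\cap\g{g}(\nu)^\perp$ for some $\gamma$, and $(1-\theta)X\in\tau$. Let $\delta\neq\pm\gamma$ be a root, and choose a nonzero $Y\in\g{g}_\delta$ in $\g{g}(\nu)$ or in $\g{g}(\nu)^\perp$. In the first case $[(1-\theta)X,(1+\theta)Y]=0$. In the second, $[(1-\theta)X,(1-\theta)Y]$ centralizes $\g{a}$. In both cases, separating weights gives $[X,Y]=[\theta X,Y]=0$, so $\langle\gamma,\delta\rangle=0$ by~\eqref{eq:norm}. Since $\Delta$ is irreducible, $\Delta=\{\pm\gamma\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{th:main}~(2)}]
We may assume that $H$ is saturated and decomposed as in Proposition~\ref{prop:splitting}. By~\eqref{eq:orbits}, we may discard $\g{z}_\Theta$ and replace each $\g{h}_i$ by a subalgebra with the same orbits. If $\g{h}_i$ is transitive, we replace it by $(\g{a}\oplus\g{n})\cap\g{g}_{\Theta_i}$. This amounts to removing $\Theta_i$ from $\Theta$ and adding $\g{a}^{\Theta_i}$ to $V$.

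By Proposition~\ref{prop:factors}, it remains to consider a nonzero, nontransitive, $\theta$-invariant algebraic subalgebra on an irreducible space. It is reductive by (A2). In rank one it is of type (e), so suppose that the rank is at least two.

Kollross~\cite{K11} proved that such an action is polar, or hyperpolar, exactly when its dual action on the compact dual space is. The dual action is hyperpolar by~\cite{KL}, so the given action is too. It is also proved in~\cite{K11} that a hyperpolar action of a reductive algebraic group on an irreducible space is orbit equivalent to a Hermann action if its cohomogeneity exceeds one. This gives (b).

If the cohomogeneity is one, the totally geodesic orbit through $o$ is singular by Lemma~\ref{lemma:trivial-slice}, and the other orbits are tubes around it. By~\cite{BT04}, this orbit is either congruent to the singular orbit of one of the five reductive subalgebras in (d), or is the fixed point set of an isometric involution. In the latter case the tubes are the orbits of the connected centralizer of the involution, and we get (b).
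\end{proof}

\begin{proof}[Proof of Corollaries~\textup{\ref{cor:rank-one}} and~\textup{\ref{cor:sections}}]
In rank one, $\Theta=\emptyset$ gives type (f) with $\g{v}=0$, and (a) is included in (e). For $\O\s{H}^2$, abelian subspaces of $\g{g}_\alpha$ have dimension at most one. So in (f), either $\dim\g{v}\leq1$ or $L$ is transitive on the unit sphere of $\g{v}$. For $\dim\g{v}\geq2$, the connected normalizer of $\g{v}$ in $\s{Spin}(7)$ has this property exactly when $\dim\g{v}\neq5$~\cite{BB}. This proves Corollary~\ref{cor:rank-one}.

Corollary~\ref{cor:sections} follows from~\eqref{eq:section}. Indeed, the section for $\g{h}_i=0$ is $B_{\Theta_i}$, and types (b), (c) and (d) are hyperpolar. Sections of type (f) have constant curvature. The same is true for nontrivial actions of type (e), by duality and~\cite[Proposition~1B.1]{PT}.
\end{proof}

\section{Polar homogeneous foliations}\label{sec:foliations}

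\begin{proof}[Proof of Theorem~\textup{\ref{th:foliations}~(1)}]
If $(\g{b},\g{v})$ is admissible, then $\g{s}_{\g{b},\g{v}}$ has the form~\eqref{eq:main}, with factors of type (a) or of type (f) with $\g{l}=0$. So $\s{S}_{\g{b},\g{v}}$ acts polarly. It acts freely because it lies in $AN$.

Conversely, let $H$ be saturated and polar without singular orbits, and decompose it as in Proposition~\ref{prop:splitting}. Then $L$ acts trivially on $\nu$. This excludes factors of type (c) and the nonreductive factors in (d). In a factor of type (f), it forces $\g{v}$ to be abelian.

By Proposition~\ref{prop:factors} and Lemma~\ref{lemma:trivial-slice}, every other factor is trivial, or transitive, or a $\theta$-invariant subalgebra of $\g{so}(1,n)$ whose orbit through $o$ is an $\R\s{H}^m$ with $0<m<n$. In the last case it contains $\g{so}(1,m)$, whose Iwasawa subalgebra is conjugate to $\g{s}_{0,\g{u}}$ with $\dim\g{u}=n-m$.

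Conjugate each factor by a suitable element of $G_{\Theta_i}$, which does not affect the other summands. We find that $\g{h}$ contains a subalgebra $\g{s}_{\g{b},\g{v}}$, with $(\g{b},\g{v})$ admissible, whose dimension is that of the $H$-orbits. The orbits of $\s{S}_{\g{b},\g{v}}$ are open and closed in those of $H$, so they coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{th:foliations}~(2)}]
Suppose that $g$ is as in the statement. Then $\Ad(g)\g{v}$ and $\g{v}'$ can differ only in components of kind (ii), where they are abelian subspaces of equal dimension in some $\g{g}_\alpha$. These are conjugate under $K_0\cap G_{\{\alpha\}}$. That group centralizes $\g{a}$ and the other components, so the foliations are congruent.

Conversely, write $\g{s}=\g{s}_{\g{b},\g{v}}$ and $\g{s}'=\g{s}_{\g{b}',\g{v}'}$, with groups $S$ and $S'$, and let an isometry $g$ take $S$-orbits to $S'$-orbits. We use two conjugacy theorems~\cite{Mostow,Vinberg}. In a real linear Lie group, the maximal connected subgroups that are triangularizable over $\R$ are conjugate. In the Lie algebra of a real algebraic group, the maximal $\R$-diagonalizable subalgebras are conjugate under the identity component.

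A connected triangularizable subgroup of $G\cong\Ad(G)$ acts freely on $M$. So $gSg^{-1}$ and $S'$ have the largest possible dimension among such subgroups of $\hat{S'}$. They are therefore conjugate, and we may assume $\Ad(g)\g{s}=\g{s}'$. Both $\g{a}$ and $\Ad(g)\g{a}$ are then maximal $\R$-diagonalizable in the normalizer of $\g{s}'$. So we may also assume that $g$ normalizes $\g{a}$.

Let $\Psi=\{\alpha\in\Lambda:\g{g}_\alpha\subseteq\g{v}'\}$. The roots occurring in $\g{s}'$ are exactly those in $\Delta^+\setminus\Delta_\Psi$. The positive system $g\Delta^+$ contains them, so it equals $\sigma\Delta^+$ for some $\sigma$ in the Weyl group of $\Delta_\Psi$. By admissibility, a representative of $\sigma$ in $G_\Psi$ normalizes $\g{b}'$ and $\g{n}\ominus\g{v}'$. After composing $g$ with its inverse, $g$ normalizes $\g{a}$ and $\g{n}$ and still maps $\g{s}$ to $\g{s}'$. Comparing the intersections with $\g{a}$ and with the simple root spaces gives the stated conditions.
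\end{proof}

\end{document}
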